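# The optimal power of interactive multiple testing with synthetic nulls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interactive procedures such as BONuS hide real observations among synthetic nulls, reveal the real/synthetic labels gradually, and allow a refit after every revelation. They control the false discovery rate (FDR) whatever the analyst does. We ask how much power the best analyst can have in two high-dimensional problems: normal means with an unknown signal direction, and linear regression with counting knockoffs. We prove that every strategy, with unlimited computation and refitting, is asymptotically a stopping rule for a one-dimensional Brownian motion whose clock is driven by the revealed labels. In the absence of a first-order phase transition, the optimal power is the value of an explicit constrained stopping problem, and approximate message passing attains it to any accuracy. No bounded number of refits is exactly optimal. The proof uses true nulls as probes of the posterior, which makes the cavity method valid under arbitrary adaptive selection.

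## 1 Introduction

### 1.1 The value of interaction

The BONuS procedure of Li et al. (2021) pools $m$ real observations with $\tilde m$ synthetic nulls and conceals which are which. The analyst discards observations one by one and learns the label of each. A discarded observation can no longer be rejected, but its label improves the fit used to rank the rest. Li et al. ask how this refitting should be done and what it gains.

They compute the limiting power of one particular learner, which averages the retained observations a fixed number of times. Its ordering never uses the revealed labels, so the value of interaction itself was left open. The difficulty is that an interactive analyst chooses among exponentially many sets of labels after seeing all the data. This destroys the independence on which exact high-dimensional calculations rest.

We characterize the power of the entire class of procedures. Theorem 1 reduces every strategy to a scalar process. Theorem 2 gives the optimal power and an efficient strategy attaining it. Corollaries 3 and 4 compare interactive and non-interactive analysts.

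### 1.2 Two high-dimensional two-groups models

There are $n=m+\tilde m$ items in uniformly random order. Item $j$ has a label $B_j$, equal to 1 if it is real and 0 if it is synthetic, and an effect $\xi_j$. Synthetic items have $\xi_j=0$. Real items have independent effects with law $(1-\gamma)\delta_0+\gamma G$, where $0<\gamma<1$ and $G$ is a law on $[-H,H]\setminus\{0\}$. Write $h_i=\int h^i\,G(dh)$. Let $W_1,\dots,W_n$ be independent $N(0,I_d)$ vectors.

* **Means model.** We observe $Z_j=\xi_jv+W_j$, where $v$ is uniform on the unit sphere. Here we assume $h_1\neq0$. The case $G=\delta_h$ is the model analyzed by Li et al.
* **Regression model.** We observe $Z_j=W_j$ and $Y=d^{-1}\sum_j\xi_jZ_j+v$, where $v\sim N(0,I_d/d)$. After rescaling, this is a linear model with $d$ samples and coefficients $\xi_j/\sqrt d$. The synthetic features are the counting knockoffs of Weinstein et al. (2017).

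Throughout, $d/m\to c\in(0,\infty)$ and $\tilde m/m\to\lambda\in(0,\infty)$. The matrix $Z$ has rows $Z_j$.

### 1.3 Related work

Interactive unmasking also underlies AdaPT (Lei and Fithian, 2018), STAR (Lei et al., 2021) and adaptive knockoffs (Ren and Candès, 2023). The closest power analyses are those of Li et al. (2021), Weinstein et al. (2017) and Chakraborty et al. (2026), each for specified learners. Chakraborty et al. find that the masking cost of their one-step procedure vanishes when $\tilde m=o(m)$. We keep $\lambda$ fixed, as Li et al. do. Spector and Fithian (2022) find asymptotically optimal knockoff statistics that are computed once from the masked data.

Bayes-optimal errors in our models are known when side information is non-adaptive (Miolane, 2017; Barbier et al., 2019). Approximate message passing (AMP) is optimal among first-order methods (Celentano et al., 2020). Our upper bound restricts neither adaptivity nor computation. Related questions in active learning have been studied by the replica method (Cui et al., 2019) and for particular learning algorithms (Cui and Lu, 2026; Cui et al., 2026).

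We borrow the cavity method (Mézard et al., 1987), pinning (Montanari, 2008; Raghavendra and Tan, 2012), Gaussian localization (Eldan, 2020) and the normality of random projections (Diaconis and Freedman, 1984). Superexponential bounds are used to obtain uniformity in a different setting by Subag (2018). The new ingredient is the use of null items as probes in Lemma A3.

### 1.4 Organization of the paper

Section 2 defines strategies and the stopping problem. Section 3 states the results, and Section 4 discusses their limits. The appendices contain the proofs.

## 2 Interactive BONuS and a stopping problem

### 2.1 Definition of a strategy

Let $D$ consist of $Z$, of $Y$ in the regression model, and of an independent random seed. A *strategy* unmasks the items one at a time, choosing each as a measurable function of $D$ and the labels already revealed. It may use $G$ and $\gamma$. Unmasking a batch is a special case.

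A strategy has *$K$ rounds* if it orders all masked items on at most $K$ occasions, the first at the start, and follows the latest order in between. One-round strategies are the non-interactive ones.

Let $N_k$ and $\tilde N_k$ count the real and synthetic items still masked after $k$ steps. For a level $\alpha\in(0,1)$, BH-BONuS stops when $N_k=0$ or
$$\frac{m}{\tilde m+1}\cdot\frac{\tilde N_k+1}{N_k\vee1}\le\alpha, \tag{1}$$
and rejects the masked real items. Every strategy controls the FDR at level $\alpha$ in finite samples (Li et al., 2021, Theorem 2, applied conditionally on $Y$ in the regression model). Let TPP be the fraction of non-nulls rejected.

Let $x_k$ be the fraction of all null items, real or synthetic, still masked after $k$ steps. Let $y_k$ be the corresponding fraction of non-nulls. Given $(D,\xi)$, the null labels appear in uniformly random order. Hence, uniformly in $k$,
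$$\tilde N_k/\tilde m=x_k+o_p(1),\qquad N_k/m=(1-\gamma)x_k+\gamma y_k+o_p(1). \tag{2}$$
In the limit, (1) therefore reads $x\le\beta y$, where $\beta=\alpha\gamma/\{1-\alpha(1-\gamma)\}<1$.

### 2.2 The scalar problem

Let $X$ be a standard Brownian motion on $[0,1]$. It represents the score of a null item as the squared norm $u$ of the posterior mean of $v$ grows. An item with effect $\xi$ has drift $\xi$. Put
$$\Lambda_u=\int e^{hX_u-h^2u/2}\,G(dh),\qquad \dot\Lambda_u=\int h\,e^{hX_u-h^2u/2}\,G(dh).$$
An event $R$ is *determined by time $u$* if $(1_R,(X_s)_{s\le u})$ is independent of the later increments of $X$. When $R$ is the event of being masked, the information available at time $u$ is
$$\mathcal I(u,R)=\mathbb E\,\frac{\gamma^2\dot\Lambda_u^2}{1-\gamma+\gamma\Lambda_u+\lambda1_R}.$$

To interpret this, let $\pi$ be the limiting law of $\omega=(\xi,B)$ for a random item. Draw $\omega\sim\pi$ and tilt the law of $(X,1_R)$ by $e^{\xi X_u-\xi^2u/2}$. Observe $X_u$ and $1_R$, and observe $B$ outside $R$. By Bayes' rule, the posterior mean $\hat\xi_u$ satisfies
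$$\mathcal I(u,R)=(1+\lambda)\,\mathbb E\hat\xi_u^2. \tag{3}$$
Thus $0\le\mathcal I<\gamma h_2$, and $\mathcal I(u,R)$ is nondecreasing in $u$ once $R$ is determined.

The information needed to reach time $u$ is the increasing function
$$\Gamma(u)=\frac{cu}{1-u}\ \ \text{(means)},\qquad \Gamma(u)=\gamma h_2-\frac{c(1-u)}{u}\ \ \text{(regression)}.$$

A *rule* consists of a horizon $q<1$ and a possibly randomized stopping time $\tau\in[0,q]\cup\{\infty\}$, the time of unmasking. It is *feasible* if
$$\mathcal I(u,\{\tau>u\})\ge\Gamma(u)\qquad\text{for all }0\le u\le q. \tag{4}$$
Its *outcome* is $(x,y)=\big(\mathbb P(\tau=\infty),\,\mathbb E[\Lambda_q;\tau=\infty]\big)$. Let $\mathcal K$ be the closure of the set of feasible outcomes, and define
$$\mathrm{TPR}^\star=\max\{y:(x,y)\in\mathcal K,\ x\le\beta y\}. \tag{5}$$
For fixed $q$, the constraints and the outcome are linear in the law of $(X,\tau)$.

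## 3 Asymptotic power analysis

### 3.1 Every strategy is a stopping rule

The paths $t\mapsto(x_{\lfloor tn\rfloor},y_{\lfloor tn\rfloor})$ on $[0,1]$ are tight. A *limit path* is a subsequential limit in distribution. It may be random. Its coordinates are nonincreasing and satisfy
$$(1-\gamma+\lambda)x(t)+\gamma y(t)=(1+\lambda)(1-t), \tag{6}$$
so they are Lipschitz.

**Theorem 1.** *Let $(x,y)$ be a limit path of any sequence of strategies. Almost surely, the following holds for every rational $T$ with $x(T)>0$. There are nondecreasing numbers $q(t)\in[0,1)$, a filtration $\mathcal H_t$ on some probability space, adapted variables $S_t$ and decreasing events $R_t\in\mathcal H_t$, all indexed by the rationals in $[0,T]$, such that:*

1. *$S_t\sim N(0,q(t))$, and $S_{t'}-S_t$ is independent of $\mathcal H_t$ for $t'>t$.*
2. *With $S_t$ in the role of $X_{q(t)}$,*
$$x(t)=\mathbb P(R_t),\qquad y(t)=\mathbb E[\Lambda_{q(t)};R_t],\qquad \mathcal I(q(t),R_t)=\Gamma(q(t)).$$
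3. *If the strategies have $K$ rounds, there are $0=t_0\le\dots\le t_K=1$ such that $R_{t'}\in\mathcal H_t$ whenever $t_{i-1}<t<t'<t_i$. If $K=1$, every $R_t$ lies in $\mathcal H_0$.*

The idea of the proof is as follows. An item known to be null drops out of the likelihood. For any fixed set of unmasked labels, its vector $Z_j$ is then an independent Gaussian direction along which to project the posterior of $v$. Such a projection is nearly normal except with probability $n^{-\Omega(1)}$. Failure along more than order $n/\log n$ nulls is therefore unlikely enough to survive a union bound over all $2^n$ sets. So revealing only $o(n)$ nulls certifies the cavity approximation for every set the analyst might choose.

### 3.2 The optimal power

The clock $q(t)$ can jump if its fixed-point equation has several solutions. The next assumption excludes such first-order phase transitions.

**Assumption 1.** For every $q$ and every $R$ determined by time $q$, the equation $\mathcal I(u,R)=\Gamma(u)$ has at most one solution $u\in[q,1]$.

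**Theorem 2.**

1. *For every $\epsilon>0$ there is a strategy, using a bounded number of rounds and of matrix–vector products, with $\mathbb P(\mathrm{TPP}\ge\mathrm{TPR}^\star-\epsilon)\to1$. In the means model this holds for every fixed unit vector $v$.*
2. *Under Assumption 1, every sequence of strategies satisfies*
$$\max_k\operatorname{dist}\big((x_k,y_k),\mathcal K\big)\xrightarrow{p}0,\qquad \mathrm{TPP}\le\mathrm{TPR}^\star+o_p(1).$$

The strategy in part 1 runs AMP, using each label once it is revealed. It unmasks an item when that item's sequence of scores triggers a near-optimal $\tau$. The first conclusion of part 2 does not involve (1), so it also limits procedures with other stopping criteria.

### 3.3 How much refitting gains

Define the Neyman–Pearson power at time $u$ by
$$\mathcal P(u)=\sup\{\mathbb E[\Lambda_u;R]:\ \mathbb P(R)\le\beta\,\mathbb E[\Lambda_u;R]\}.$$
For $G=\delta_h$, this is the limiting power of BH for $N(0,1)$ against $N(h\sqrt u,1)$. Under Assumption 1, let $\underline q$ solve $\mathcal I(u,\Omega)=\Gamma(u)$, which corresponds to all labels being masked. Let $\bar q$ solve $\mathcal I(u,\emptyset)=\Gamma(u)$, which corresponds to all labels being known. Let $\mathrm{TPR}_K$ be the limit superior of the supremum of $\mathbb E\,\mathrm{TPP}$ over $K$-round strategies.

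**Corollary 3.** *Under Assumption 1, for every $K$,*
$$\mathcal P(\underline q)=\mathrm{TPR}_1\le\mathrm{TPR}_K<\mathrm{TPR}^\star<\mathcal P(\bar q),$$
*and $\mathrm{TPR}_K\to\mathrm{TPR}^\star$ as $K\to\infty$.*

So interaction strictly improves on the best non-interactive statistic, but it never removes the whole cost of masking. It does protect against using too many synthetic nulls.

**Corollary 4.** *In the means model, with or without Assumption 1, $\mathrm{TPR}_1\to0$ as $\lambda\to\infty$, while $\mathrm{TPR}^\star$ is nonincreasing in $\lambda$ with a positive limit.*

Assumption 1 can be checked directly.

**Proposition 5.** *Assumption 1 holds in each of these cases:*

1. *the means model with $G$ supported on $(0,2]$, and the regression model with $H\le2$;*
2. *the means model with $\{c+\gamma^2h_1^2/(1+\lambda)\}^2>c\gamma H^2h_2$, and hence for all sufficiently small or large $c$;*
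3. *the means model with $G=\delta_4$, $\gamma=0.1$, $c=0.2$ and $\lambda\le3$;*
4. *the regression model with $c>\gamma\{27+32\log^2((1+\lambda)/\gamma)\}$, for every $G$.*

Case 3 is the numerical example of Li et al. over their recommended range of $\lambda$. At $\lambda=1$, their one-step learner separates null and non-null scores by about $2.14$ standard deviations. The proof of case 3 shows that the best non-interactive learner already achieves $4\sqrt{\underline q}>3.5$.

## 4 Discussion

Theorem 1 and the achievability half of Theorem 2 do not need Assumption 1. The matching upper bound does. When the assumption fails, we expect inefficient strategies to exceed (5) for some parameters, and we do not identify their optimum.

The optimal strategy uses $G$ and $\gamma$, although its FDR guarantee does not. We have also assumed bounded effects, and $h_1\ne0$ in the means model. Centered signals would require a spectral initialization. Paired model-X knockoffs would lead to a two-dimensional score. Neither extension is proved here.

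## Appendix A. Proof of Theorem 1

### A.1 Proof setup

Until Section A.5 we work under the law $\mathbb Q$ in which the $\omega_j=(\xi_j,B_j)$ are i.i.d. with $\mathbb Q(B_j=1)=m/n$. Their common law tends to $\pi$ in total variation. Extend the strategy arbitrarily to label sequences that were previously impossible, keeping its number of rounds.

Let $A_t$ be the set of the first $\lfloor tn\rfloor$ unmasked items. Put $b_{t,j}=B_j$ for $j\in A_t$ and $b_{t,j}=*$ otherwise. Write $\pi(\cdot\mid b)$ for the law given $B=b$, with $\pi(\cdot\mid *)=\pi$. Define the oracle scores
$$s_j=Z_j\cdot v\ \ \text{(means)},\qquad s_j=Z_j\cdot v+\xi_j|Z_j|^2/d\ \ \text{(regression)},$$
and the kernel
$$\Pi(d\omega\mid s,b)\propto\pi(d\omega\mid b)\,e^{\xi s-\xi^2/2}.$$
The empirical law of $(\omega_j,s_j)$ converges, with second moments, to the law in which $\omega\sim\pi$ and $s\mid\omega\sim N(\xi,1)$.

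We introduce side information, which the strategy does not see. Let $\ell=\lceil n/\sqrt{\log n}\rceil$ and $\ell'=\lceil\log n\rceil$. Independently, draw $r$, $L$ and $L'$ uniformly from $[0,\sqrt n]$, $[\ell]$ and $[\ell']$. Also draw uniform indices $J_i,I_i\in[n]$, a standard Gaussian vector $g$ and standard Gaussian scalars $g_i$. The side information consists of $r,L,L'$ and

* (S1) $O=rv+\sqrt r\,g$;
* (S2) $(J_i,\xi_{J_i})$ for $i<L$;
* (S3) $(I_i,\ \omega_{I_i},\ s_{I_i}+g_i/\ell')$ for $i<L'$.

Let $\mathcal G_t$ be generated by $D$, $(b_{t,j})_j$ and the side information. Put $J=J_L$, a uniform index independent of $\mathcal G_t$, and $\mathcal G_t^+=\mathcal G_t\vee\sigma(J,\xi_J)$. Define
$$\hat v_t=\mathbb E[v\mid\mathcal G_t],\quad q_t=|\hat v_t|^2\wedge1,\quad \hat\xi_{t,j}=\mathbb E[\xi_j\mid\mathcal G_t],\quad S_{t,j}=\mathbb E[s_j\mid\mathcal G_t,\xi_j=0].$$
Set $S_{t,j}=0$ if its conditioning event is impossible. A superscript $+$ refers to $\mathcal G_t^+$.

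The event $\{A_t=A\}$ is a function of $(D,B_A)$. Consequently:

> **(I)** On $\{A_t=A\}$, the posterior is the one obtained by revealing the labels of the fixed set $A$.

In Sections A.2 and A.3 we fix $t$ and omit it from the notation.

### A.2 Decorrelation and one-item posteriors

For a law $\mu$ on $\mathbb R^d$ with mean $\hat v$ and covariance $C$, put $q=|\hat v|^2\wedge1$ and
$$\Delta(\mu)=\|C\|_F+\int\big||v-\hat v|^2-(1-q)\big|\,d\mu.$$

**Lemma A1.**

1. *The posteriors of $v$ given $\mathcal G$ and $\mathcal G^+$ satisfy $\mathbb E\Delta=O(n^{-1/8})$. Moreover, $v\cdot\hat v-q$ and $q^+-q$ tend to zero in probability.*
2. *Let $f(\omega,s)$ be bounded and uniformly Lipschitz in $s$, and write $f_j=f(\omega_j,s_j)$. For uniformly bounded $\mathcal G$-measurable weights $V_j$,*
$$n^{-1}\sum_jV_j\{f_j-\mathbb E[f_j\mid\mathcal G]\}\xrightarrow{p}0.$$

*Proof.* (1) View $O$ as the value at time $r$ of a Brownian motion with drift $v$. The filtering equation gives $\frac{d}{dr}\mathbb E[|\hat v|^2\mid r]=\mathbb E[\|C\|_F^2\mid r]$. Since $\mathbb E|v|^2=1$, averaging over $r$ gives $\mathbb E\|C\|_F^2\le n^{-1/2}$. The first two claims now follow from
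$$|v-\hat v|^2=|v|^2-|\hat v|^2-2\hat v\cdot(v-\hat v),\qquad \mathbb E[\{\hat v\cdot(v-\hat v)\}^2\mid\mathcal G]\le|\hat v|^2\|C\|_F,$$
and $\mathbb E\big||v|^2-1\big|=O(n^{-1/2})$. The same argument applies to $\mathcal G^+$. Orthogonality of martingale increments over the values of $L$ gives $\mathbb E|\hat v^+-\hat v|^2\le1/\ell$.

(2) Assume that $f$ is real and $|f|\le1$. Let $I=I_{L'}$, and let $\tilde f$ be $f$ evaluated at the next observation of type (S3). Revealing that observation lowers the expected posterior variance of $f_J$ by at least $\mathbb E\operatorname{Cov}(f_J,\tilde f\mid\mathcal G,I,J)^2$. Telescoping over $L'$ bounds this quantity by $1/\ell'$. As $\mathbb E|\tilde f-f_I|\to0$, we obtain
$$n^{-2}\sum_{i,j}\mathbb E|\operatorname{Cov}(f_i,f_j\mid\mathcal G)|\to0.$$
This controls the conditional variance of the weighted average. ∎

**Lemma A2.** *For bounded $f$, write $\Pi f(s,b)=\int f(\omega,s)\,\Pi(d\omega\mid s,b)$. Then*
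$$\mathbb E\big|\mathbb E[f(\omega_J,s_J)-\Pi f(s_J,b_J)\mid\mathcal G,J]\big|\to0.$$

*Proof.* With probability tending to one, $J$ is not among the indices in (S2) or (S3). Whether $J\in A_t$ is determined by $(D,\omega_{-J})$, so (I) lets us treat $B_J$ as either observed or unobserved.

In the means model, condition also on $v$ and $\omega_{-J}$. The likelihood of $\omega_J$ is then proportional to $e^{\xi s_J-\xi^2/2}$, which proves the claim.

In the regression model, condition also on $\omega_{-J}$. This determines $s_J=Z_J\cdot(Y-d^{-1}\sum_{i\ne J}\xi_iZ_i)$. The likelihood from $Y$ is proportional to $\exp\{\xi s_J-\xi^2|Z_J|^2/(2d)\}$, and $|Z_J|^2/d\to1$.

It remains to account for (S1) and (S3). Changing $\xi_J$ moves the mean of $O$ by at most $2H\sqrt r|Z_J|/d=O_p(n^{-1/4})$ standard deviations. It moves observation $i$ of (S3) by at most $2H\ell'|Z_{I_i}\cdot Z_J|/d$ standard deviations, and these shifts sum to $o_p(1)$. The law of these observations thus changes by $o_p(1)$ in total variation, uniformly in $\xi_J$. Conditioning on them changes the posterior of $\omega_J$ by $o(1)$ in expected total variation. ∎

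### A.3 Null probes and the fixed-point identity

**Lemma A3.** *For every real $a$,*
$$\mathbb E\Big[1\{\xi_J=0\}\,\big|\mathbb E[e^{ias_J}\mid\mathcal G^+]-e^{iaS_J-a^2(1-q)/2}\big|\Big]\to0.$$

*Proof.* First fix a law $\mu$, and put $w=v-\hat v$ and $\sigma^2=1-q$. Define
$$e(\mu,z)=\Big|\int e^{iaz\cdot w}\,d\mu-e^{-a^2\sigma^2/2}\Big|^2.$$
For $z\sim N(0,I_d)$,
$$\mathbb E\,e(\mu,z)=\iint\big(e^{-a^2|w-w'|^2/2}-e^{-a^2\sigma^2}\big)\,d\mu\,d\mu-2e^{-a^2\sigma^2/2}\int\big(e^{-a^2|w|^2/2}-e^{-a^2\sigma^2/2}\big)\,d\mu.$$
Since $\iint|w\cdot w'|\,d\mu\,d\mu\le\|C\|_F$, this is at most $2a^2\Delta(\mu)$.

Call $j$ a *probe* if $j\in\{J_1,\dots,J_L\}$, $\xi_j=0$, and $j$ is not an index in (S3). For a fixed $A\subseteq[n]$, let $\mu_A$ be the posterior of $v$ given $D$, $B_A$, the side information and $(J,\xi_J)$.

In both models, given which items are probes, their vectors $Z_j$ are i.i.d. standard Gaussian and independent of all other variables generating the data and side information. They do not enter $\mu_A$. Say that probe $j$ is *bad for $A$* if
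$$\Delta(\mu_A)\le n^{-1/10}\quad\text{and}\quad e(\mu_A,Z_j)>n^{-1/20}.$$
Conditionally on everything except the probe vectors, these events are independent across probes. Each has probability at most $2a^2n^{-1/20}$.

A union bound over $A$ and over subsets of probes gives, for large $n$,
$$\mathbb Q\big(\text{some }A\text{ has at least }30n/\log n\text{ bad probes}\big)\le4^n(2a^2n^{-1/20})^{30n/\log n}\to0,$$
because $\log4<3/2$. In particular, the adaptive set $A_t$ has fewer than $30n/\log n=o_p(L)$ bad probes with probability tending to one.

The set of bad probes for $A_t$ is a symmetric function of $J_1,\dots,J_L$. Given $L$, these indices are exchangeable, and $J_L$ repeats an earlier index with probability $o(1)$. Hence $J$ is bad for $A_t$ with probability $o(1)$.

By (I), $\mu_{A_t}$ is the posterior given $\mathcal G^+$. By Lemma A1, $\Delta(\mu_{A_t})\le n^{-1/10}$ with probability tending to one, and $q^+-q\to0$. Finally, on $\{\xi_J=0\}$ we have $s_J=Z_J\cdot v$ and $S_J=Z_J\cdot\hat v^+$, and $J$ is a probe except with probability $o(1)$. ∎

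**Lemma A4.** *Let $\kappa=c/(1+\lambda)$. Up to $o_p(1)$,*
$$\frac1n\sum_j\hat\xi_js_j=q\,(\kappa+\mathbb E_\pi\xi^2)\ \ \text{(means)},\qquad \frac1n\sum_j\hat\xi_j(s_j-\xi_j)=\kappa(1-q)\ \ \text{(regression)}.$$

*Proof.* In the regression model, $\hat v=Y-d^{-1}Z^\top\hat\xi$. Take the inner product with $v$, and use $Y\cdot v\to1$, Lemma A1 and $\max_j\big||Z_j|^2/d-1\big|\to0$.

In the means model, condition on $D$, all the $\omega_j$ and the side information. The density of $v$ then depends only on its inner products with $Z^\top\xi$, $O$ and the $Z_{I_i}$. Let $P$ be the projection onto the span of these $O(\log n)$ vectors. By reflection symmetry, $v$ and $Pv$ have the same conditional mean. Hence $\hat v=\mathbb E[Pv\mid\mathcal G]$.

After normalization, these vectors have pairwise inner products uniformly $O_p(n^{-1/5})$. The same bound holds for their inner products with $v$, except for the first vector. For that one,
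$$v\cdot Z^\top\xi=|\xi|^2(1+o_p(1)),\qquad |Z^\top\xi|^2=|\xi|^2(d+|\xi|^2)(1+o_p(1)).$$
Therefore $|Pv-Z^\top\xi/(d+n\mathbb E_\pi\xi^2)|\to0$ in probability. It also tends to zero in $L^1$, since both terms are bounded in $L^2$. Thus $\hat v=Z^\top\hat\xi/(d+n\mathbb E_\pi\xi^2)+o_p(1)$. Take the inner product with $v$ and apply Lemma A1. ∎

### A.4 The limiting score process

Lemmas A1–A3 show that, for bounded $\mathcal G_t$-measurable weights and bounded Lipschitz $f$, these averages tend to zero in probability:
$$\frac1n\sum_jV_j\{f(\omega_j,s_j)-\Pi f(s_j,b_{t,j})\},\qquad \frac1n\sum_jV_j(\xi_j-\hat\xi_{t,j}),$$
$$\frac1n\sum_jV_j1\{\xi_j=0\}\big\{e^{ias_j}-e^{iaS_{t,j}-a^2(1-q_t)/2}\big\}. \tag{7}$$

Give item $j$ a record consisting of $\omega_j$, $1\{\xi_j=0\}$, $s_j$ and, for each rational $t$, the *time-$t$ coordinates* $(S_{t,j},\hat\xi_{t,j},b_{t,j})$. For a $K$-round strategy, add further time-$t$ coordinates. For each rational $t'>t$, record whether $j$ would still be masked at time $t'$ under the order in force at time $t$.

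The empirical laws of the records are tight. Only $S_{t,J}$ needs an argument. Jensen's inequality gives $\mathbb E[S_{t,J}^2;\xi_J=0]\le\mathbb Es_J^2$. Also, $\Pi(\xi=0\mid s,b)$ is bounded below for $|s|\le M'$, so Lemma A2 gives
$$\mathbb Q(|S_{t,J}|>M,\ |s_J|\le M')\le C_{M'}\,\mathbb Q(|S_{t,J}|>M,\ \xi_J=0)+o(1).$$
Let $M\to\infty$ and then $M'\to\infty$.

Pass to a subsequence along which the empirical law, the $q_t$, the path and the normalized round boundaries converge jointly in distribution. Fix a realization $P$, $q(\cdot)$ of the limit. Let $\mathcal H_t$ be generated by the coordinates of time at most $t$.

Apply (7) with $V_j$ a bounded continuous function of finitely many such coordinates. Countably many choices of $V$, $f$ and $a$ suffice. So for almost every realization,
$$P(d\omega\mid\mathcal H_t,s)=\Pi(d\omega\mid s,b_t),\qquad P(ds\mid\mathcal H_t,\xi=0)=N(S_t,1-q(t)),\qquad \hat\xi_t=\mathbb E_P[\xi\mid\mathcal H_t]. \tag{8}$$
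Lemma A4 also passes to the limit, because $\hat\xi$ is bounded and the $s_j$ have bounded second moments.

Define $dP_0=e^{-\xi s+\xi^2/2}\,dP$. This is a probability measure under which $\omega\sim\pi$ and $s\sim N(0,1)$ are independent. The first identity in (8) gives $P_0(d\omega\mid\mathcal H_t,s)=\pi(d\omega\mid b_t)$. The measures $P$ and $P_0$ agree on $\{\xi=0\}$, which has positive conditional probability. Hence
$$\mathbb E_0[e^{ias}f(\omega)\mid\mathcal H_t]=e^{iaS_t-a^2(1-q(t))/2}\,\pi(f\mid b_t). \tag{9}$$

For $t'>t$, apply (9) at both times and use the tower property:
$$\mathbb E_0[e^{ia(S_{t'}-S_t)}f(\omega)\mid\mathcal H_t]=e^{-a^2(q(t')-q(t))/2}\,\pi(f\mid b_t).$$
So $q$ is nondecreasing, and the increment is Gaussian and independent of $\mathcal H_t$. Taking expectations in (9) shows that $S_t\sim N(0,q(t))$ is independent of $\omega$ under $P_0$. This proves part 1.

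Put $R_t=\{b_t=*\}$. On $R_t$, the conditional law of $\omega$ given $\mathcal H_t$ under $P_0$ is $\pi$. Together with the independence just shown, this makes $(S_t,1_{R_t})$ independent of $\omega$ under $P_0$. By (9), the density $dP/dP_0$ on $\mathcal H_t\vee\sigma(\omega)$ is $e^{\xi S_t-\xi^2q(t)/2}$.

This is the tilted experiment of Section 2.2. It yields the formulas for $x(t)$ and $y(t)$, together with $(1+\lambda)\mathbb E_P\hat\xi_t^2=\mathcal I(q(t),R_t)$.

Write $q=q(t)$. Under $P$ we have $\mathbb E[s\mid\mathcal H_t]=S_t+(1-q)\hat\xi_t$ and $\mathbb E[\xi S_t]=q\,\mathbb E\xi^2$. Therefore
$$\mathbb E[\hat\xi_ts]=q\,\mathbb E\xi^2+(1-q)\,\mathbb E\hat\xi_t^2.$$
Substitution in Lemma A4 gives
$$(1-q)\,\mathbb E\hat\xi_t^2=\kappa q\ \ \text{(means)},\qquad q\,(\mathbb E\xi^2-\mathbb E\hat\xi_t^2)=\kappa(1-q)\ \ \text{(regression)}.$$
In both cases $q<1$ and $\mathcal I(q,R_t)=\Gamma(q)$. This proves part 2.

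If no round begins between $t$ and $t'$, the extra time-$t$ coordinate equals $1_{R_{t'}}$. This proves part 3. The theorem thus holds under $\mathbb Q$, with $P_0$ as the probability in its statement.

### A.5 Fixing the number of real items

The actual law is $\mathbb P=\mathbb Q(\cdot\mid\sum_jB_j=m)$. Stop the strategy when $x_k$ first falls below $\epsilon$. Let $\mathcal A$ be generated by $D$, $\xi$ and the labels revealed by then.

Under $\mathbb Q$, given $\mathcal A$, the remaining null labels are i.i.d. Bernoulli with parameter bounded away from 0 and 1. Whenever $\sum_jB_j=m$ is possible, there are at least $\epsilon\tilde m-1$ of them. So $\mathbb Q(\sum_jB_j=m\mid\mathcal A)=O((\epsilon n)^{-1/2})$, while $\mathbb Q(\sum_jB_j=m)\asymp n^{-1/2}$.

Hence $d\mathbb P/d\mathbb Q$ is bounded on $\mathcal A$, uniformly in $n$. Along a common subsequence, the limit law of the stopped path under $\mathbb P$ is absolutely continuous with respect to that under $\mathbb Q$. Letting $\epsilon\downarrow0$ along a sequence completes the proof. ∎

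## Appendix B. Proof of Theorem 2

### B.1 Creating slack

**Lemma B1.** *For $x_0,\epsilon\in(0,1]$ there is $\delta\in(0,1)$ with the following property. Suppose $\mathbb P(R)\ge x_0$, and $R'$ is obtained from $R$ by independent deletion with probability $\epsilon$. Then $\mathcal I(u,R')\ge\mathcal I(u,R)+\delta$ whenever $\Gamma(u)\ge-1$.*

*Proof.* The increase is $\epsilon\,\mathbb E[\psi_u;R]$, where
$$\psi_u=\frac{\lambda\gamma^2\dot\Lambda_u^2}{(1-\gamma+\gamma\Lambda_u)(1-\gamma+\lambda+\gamma\Lambda_u)}.$$
For $u>0$, $\dot\Lambda_u$ is strictly increasing in $X_u$, so $\psi_u>0$ almost surely. In the means model also $\psi_0>0$. In the regression model, $\Gamma(u)\ge-1$ keeps $u$ away from zero. The integral of the quantile function of $\psi_u$ over $[0,x_0]$ is continuous and positive on the relevant compact interval. It is a lower bound for $\mathbb E[\psi_u;R]$. ∎

Suppose a rule has $x\ge x_0$ and violates (4) by at most $\delta/2$. Stopping at time zero with probability $\epsilon$ then makes it feasible with margin $\delta/2$, and multiplies its outcome by $1-\epsilon$.

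We also use the Cauchy–Schwarz bound $y\le e^{H^2/2}\sqrt x$. It holds on $\mathcal K$ and, by Theorem 1 and continuity, along every limit path.

### B.2 The upper bound

Fix a realization as in Theorem 1. We first show that $q(\cdot)$ extends continuously to $[0,T]$.

Suppose it jumps from $q_-$ to $q_+$ at some time. The $S_t$ have one-sided $L^2$ limits $S_\pm$ there. The events $R_t$ have the same limit $R$ from both sides, up to a null set, because $x$ is continuous. The increment $S_+-S_-$ is independent of $(S_-,1_R)$. Passing to the limit in part 2 of Theorem 1 gives $\mathcal I(q_\pm,R)=\Gamma(q_\pm)$. This contradicts Assumption 1.

Now take a rational grid $0=t_0<\dots<t_M=t\le T$. Interpolate the $S_{t_i}$ by independent Brownian bridges to obtain a Brownian motion with $X_{q(t_i)}=S_{t_i}$. Set $\tau=q(t_i)$ on $R_{t_{i-1}}\setminus R_{t_i}$, and $\tau=\infty$ on $R_t$. This is a rule with horizon $q(t)$ and outcome $(x(t),y(t))$.

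We check (4). Since $\mathcal I(0,\Omega)>\Gamma(0)$, Assumption 1 gives $q(0)=\underline q$ and shows that (4) holds for $u<q(0)$. For $u\ge q(0)$, take the last $i$ with $q(t_i)\le u$. Then
$$\mathcal I(u,\{\tau>u\})=\mathcal I(u,R_{t_i})\ge\mathcal I(q(t_i),R_{t_i})=\Gamma(q(t_i)).$$
By uniform continuity, the violation of (4) tends to zero with the mesh. Lemma B1 gives $(x(t),y(t))\in\mathcal K$.

As $(0,0)\in\mathcal K$ and paths are continuous, every limit path lies entirely in $\mathcal K$. This proves the distance statement. By (2), any limit of the stopping point satisfies $x\le\beta y$ or $y=0$, which proves the bound on TPP. ∎

### B.3 State evolution

Let $U_j$ be independent uniform variables and put $\rho=(1+\lambda)/c$. Fix constants $\eta_k$ and bounded Lipschitz functions $f_k(S^1,\dots,S^k,B,U)$ for $k\ge0$. Let $f^k\in\mathbb R^n$ be their values on the items. Consider the following AMP iterations.

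In the means model,
$$\hat v^{k+1}=\eta_k\Big(d^{-1}Z^\top f^k-\sum_{l=1}^ko_{kl}\hat v^l\Big),\qquad S^{k+1}=Z\hat v^{k+1}-\eta_kf^k.$$
In the regression model,
$$\hat v^{k+1}=\eta_k\Big(Y-d^{-1}Z^\top f^k+\sum_{l=1}^ko_{kl}\hat v^l\Big),\qquad S^{k+1}=Z\hat v^{k+1}+\eta_kf^k.$$

We use the standard state evolution theorem (Bayati and Montanari, 2011; Javanmard and Montanari, 2013; see Celentano et al., 2020, for these two models with memory and side information). For fixed $K$, the empirical law of $(\omega_j,U_j,S_j^1,\dots,S_j^K)$ converges in probability to a law with $S^k=\mu_k\xi+\zeta_k$. Here $\zeta\sim N(0,\Sigma)$ is independent of $(\omega,U)$, and the coefficients are $o_{kl}=\rho\,\mathbb E\,\partial_{S^l}f_k$.

In the means model,
$$\mu_{k+1}=\eta_k\rho\,\mathbb E[\xi f_k],\qquad \Sigma_{k+1,l+1}=\mu_{k+1}\mu_{l+1}+\eta_k\eta_l\rho\,\mathbb E[f_kf_l].$$
In the regression model,
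$$\mu_{k+1}=\eta_k,\qquad \Sigma_{k+1,l+1}=\eta_k\eta_l\{1+\rho\,\mathbb E[(\xi-f_k)(\xi-f_l)]\}.$$

### B.4 The optimal strategy

**Step 1: a strict rule.** We have $\mathrm{TPR}^\star>0$: for small $q>0$, stopping only at time $q$ is feasible, and $\mathcal P(q)>0$ because $\Lambda_q$ is unbounded.

Take feasible rules whose outcomes $(x_i,y_i)$ converge to a maximizer in (5). The limit has $y>x>0$, so their horizons $q_i$ stay away from zero. At time $q_i$, additionally stop with probability $\epsilon$ every surviving path with $\Lambda_{q_i}<y_i/x_i$. This raises $y-(y_i/x_i)x$ from zero to
$$\tfrac\epsilon2\,\mathbb E\big[|\Lambda_{q_i}-y_i/x_i|;\tau=\infty\big].$$
This is bounded below uniformly in $i$, since the laws of $\Lambda_q$ are atomless and vary continuously for $q>0$. For large $i$, the new outcome therefore satisfies $x<\beta y$.

By Lemma B1, we obtain a rule $(q,\tau)$ that is feasible with a positive margin, has $x<\beta y$, and has $y$ as close as desired to $\mathrm{TPR}^\star$. It remains to realize its outcome approximately.

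**Step 2: the ideal iteration.** Put $u_0=0$ and
$$u_{k+1}=\Gamma^{-1}\big(\mathcal I(u_k,\{\tau>u_k\})\big).$$
Because of the margin, the $u_k$ increase strictly and reach $u_K\ge q$ for some finite $K$. Define $a_k=\mathbb P(\tau\le u_k\mid X_{u_1},\dots,X_{u_k})$. Conditioning on later values of $X$ does not change $a_k$, so $a_k\le a_{k+1}$.

In round $k$, unmask the items with $U<a_k(S^1,\dots,S^k)$. Let $\hat\xi(u,S,b)$ be the mean of $\xi$ under the law proportional to $\pi(d\omega\mid b)e^{\xi S-\xi^2u/2}$. With $S^0=0$, take $f_k=\hat\xi(u_k,S^k,B)$ on unmasked items and $f_k=\hat\xi(u_k,S^k,*)$ on masked ones. Take $\eta_k=1-u_{k+1}$ in the means model and $\eta_k=u_{k+1}$ in the regression model.

We claim that the recursions of Section B.3 give $\mu_k=u_k$ and $\Sigma_{kl}=u_{k\wedge l}$. Suppose this holds through step $k$. Then $f_0,\dots,f_k$ are successive posterior means, so by (3), for $l\le k$,
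$$\rho\,\mathbb E[f_kf_l]=\rho\,\mathbb E[\xi f_l]=\Gamma(u_{l+1})/c,\qquad \rho\,\mathbb E[(\xi-f_k)(\xi-f_l)]=\{\gamma h_2-\Gamma(u_{k+1})\}/c.$$
Substitution gives $\mu_{k+1}=u_{k+1}$ and $\Sigma_{k+1,l+1}=u_{l+1}$ in both models.

The ideal scores are thus a Brownian motion with drift $\xi$, observed at the times $u_k$. The fractions left masked after round $K$ are the outcome $(x,y)$.

**Step 3: smoothing.** Choose Lipschitz functions $a_k^\epsilon$ with values in $[0,1]$, nondecreasing in $k$, that converge almost everywhere to $a_k$. Unmask when $U<a_k^\epsilon$, and use
$$f_k^\epsilon=\chi\,\hat\xi(u_k,S^k,B)+(1-\chi)\,\hat\xi(u_k,S^k,*),\qquad \chi=1\wedge\frac{(a_k^\epsilon-U)_+}{\epsilon}.$$
These functions are bounded and Lipschitz, and they use only revealed labels.

The ideal covariance is nonsingular. By induction on $k$, the state evolution laws therefore converge to the ideal ones in total variation as $\epsilon\to0$. So the final masked fractions converge in probability to limits arbitrarily close to $(x,y)$.

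Since $x<\beta y$, (2) shows that BONuS stops no later than this point with probability tending to one. In the means model the strategy is rotation invariant, so its performance is the same for every $v$. ∎

## Appendix C. Proofs of the remaining results

### C.1 Proof of Corollary 3

By the Neyman–Pearson lemma, $\mathcal P(u)$ is attained by an upper level set of $\Lambda_u$. It is continuous and strictly increasing, with $\mathcal P(0+)=0$.

*One round.* Theorem 1 gives $R_t\in\mathcal H_0$, so $y(t)=\mathbb E[\Lambda_{q(0)};R_t]$. Hence $\mathrm{TPR}_1\le\mathcal P(\underline q)$. For the reverse inequality, apply Steps 2 and 3 of Section B.4 to rules that stop only at a time $q<\underline q$. These use no labels before the final selection.

*$K$ rounds.* Take a limit path of $K$-round strategies and a time $\hat t$ with $0<x(\hat t)\le\beta y(\hat t)$. By part 3 of Theorem 1, the event $R=\bigcap_{t'<\hat t}R_{t'}$ lies in $\mathcal H_t$ for some rational $t<\hat t$. Then
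$$x(\hat t)=\mathbb P(R),\qquad y(\hat t)=\mathbb E[\Lambda_{q(t)};R],$$
and $\mathbb P(R_t\setminus R)>0$ by (6).

Follow the grid rules of Section B.2 up to $t$. At time $q(t)$, stop each path in $R_t\setminus R$ with probability $1/2$, leaving an event $R'$. Then $\mathcal I(q(t),R')>\Gamma(q(t))$, so (4) continues to hold up to some $q'>q(t)$. At time $q'$, keep the part of $R'$ of probability $x(\hat t)$ on which $\Lambda_{q'}$ is largest.

The conditional law of $X_{q'}$ has full support on both $R$ and $R'\setminus R$. So the resulting outcome has $y'>y(\hat t)$, and $y'$ does not depend on the grid. Lemma B1 gives $(x(\hat t),y')\in\mathcal K$, and thus $y(\hat t)<\mathrm{TPR}^\star$.

Every subsequential limit of TPP is therefore almost surely below $\mathrm{TPR}^\star$. Applying this to strategies that approach $\mathrm{TPR}_K$ gives $\mathrm{TPR}_K<\mathrm{TPR}^\star$. Convergence as $K\to\infty$ follows from Theorem 2.

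*All labels known.* Consider feasible rules with $x\ge x_0$. Lemma B1 with $\epsilon=1$ gives $\Gamma(q)\le\mathcal I(q,\emptyset)-\delta$, unless $\Gamma(q)<-1$. By continuity and Assumption 1, $q\le\bar q-\delta'$ for some fixed $\delta'>0$. A maximizer in (5) has $x>0$, so $\mathrm{TPR}^\star\le\mathcal P(\bar q-\delta')<\mathcal P(\bar q)$. ∎

### C.2 Proof of Corollary 4

For one-round strategies, Theorem 1 bounds the power by $\mathcal P(q(0))$, where
$$\Gamma(q(0))=\mathcal I(q(0),\Omega)\le\gamma^2H^2e^{H^2}/\lambda.$$
This forces $q(0)\to0$ as $\lambda\to\infty$.

Since $\mathcal I$ is nonincreasing in $\lambda$, so is $\mathrm{TPR}^\star$. Stopping half the paths at time zero gives $\mathcal I\ge\gamma^2h_1^2/2$ for every $\lambda$. Hence $\mathrm{TPR}^\star\ge\frac12\mathcal P(\Gamma^{-1}(\gamma^2h_1^2/2))>0$. ∎

### C.3 Proof of Proposition 5

Let $V_u$ be the posterior variance of $\xi$ in the experiment (3). The filtering equation gives $\partial_u\mathcal I=(1+\lambda)\mathbb EV_u^2$. Also $(1+\lambda)\mathbb EV_u=\gamma h_2-\mathcal I$, and Jensen's inequality gives $\mathcal I\ge\gamma^2h_1^2/(1+\lambda)$.

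It suffices to show that $\partial_u\mathcal I<\Gamma'$ at every root of $\mathcal I=\Gamma$. At a root,
$$\Gamma'=\frac{\mathcal I}{u(1-u)}=\frac{(c+\mathcal I)^2}{c}\ \ \text{(means)},\qquad \Gamma'=\frac{\gamma h_2-\mathcal I}{u(1-u)}=\frac c{u^2}\ \ \text{(regression)}.$$

*Case 1.* In the means model, $V_u\le\hat\xi_u(2-\hat\xi_u)$, so $\partial_u\mathcal I<4\mathcal I$. In the regression model, $V_u<4$, so $\partial_u\mathcal I<4(\gamma h_2-\mathcal I)$. Now use $u(1-u)\le1/4$.

*Case 2.* Since $V_u\le H^2$, we have $\partial_u\mathcal I\le\gamma H^2h_2$. Compare this with $(c+\mathcal I)^2/c$.

*Case 3.* For any observed event $F$, Cauchy–Schwarz gives $\mathbb E\hat\xi_u^2\ge\mathbb E[\xi;F]^2/\mathbb P(F)$. With $F=\{X_u>4u\}$ and $\bar\Phi$ the normal tail, this yields
$$\mathcal I\ge\frac{0.04}{0.05+3.9\,\bar\Phi(4\sqrt u)}.$$
At a root, $u=\mathcal I/(0.2+\mathcal I)$. Starting from $\mathcal I\ge0.04$, three applications give $\mathcal I\ge0.159$, then $\mathcal I\ge0.6$, then $\mathcal I\ge0.78$. In particular $4\sqrt u>3.5$. Since $V_u\le4$,
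$$\partial_u\mathcal I\le4(1.6-0.78)<4.8<\Gamma'.$$

*Case 4.* The posterior mean minimizes conditional squared error. So for any function $\varphi$,
$$u^2\,\mathbb EV_u^2\le\mathbb E\{\sqrt u\,\xi-\varphi(X_u/\sqrt u)\}^4.$$
Take $\varphi$ to be soft thresholding at $\theta$, where $\theta^2=2\log((1+\lambda)/\gamma)$. For standard normal $g$, the fourth moment is $\mathbb E(|g|-\theta)_+^4\le3e^{-\theta^2/2}$ on nulls. On non-nulls it is at most $\mathbb E(|g|+\theta)^4\le24+8\theta^4$. Hence
$$u^2\,\partial_u\mathcal I\le\gamma\{27+32\log^2((1+\lambda)/\gamma)\}<c.\qquad∎$$
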